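\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Per}{Per}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cY}{\mathcal{Y}}

\title[Finitely generated normal subgroups]{Automorphisms of finitely generated normal subgroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Ivanov's metaconjecture for every nontrivial finitely generated normal subgroup $N$ of the extended mapping class group of a closed orientable surface of genus at least four: the automorphism group and the abstract commensurator of $N$ are both the extended mapping class group. Unlike the theorem of Brendle and Margalit, this result has no hypothesis on the supports of the elements of $N$. More generally, on all but finitely many surfaces, an isomorphism between infinite finitely generated subgroups with normalizers of finite index is induced by a homeomorphism, unless the subgroups have infinitely many ends or are virtually surface groups. If $N$ had too many automorphisms, it would act on trees built from limits of domains on the surface. We show that all of these actions have fixed points.
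\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S=S_{g,b}$ is a compact connected orientable surface with genus $g$ and $b$ holes. We write $\Gamma^*$ for its extended mapping class group and $\Gamma$ for the subgroup of orientation-preserving classes. We assume that $S$ is \emph{nonexceptional}, meaning that $3g-3+b\geq 2$ and that $(g,b)$ is neither $(1,2)$ nor $(2,0)$.

By the work of Ivanov \cite{Iv2}, Korkmaz \cite{Ko} and Luo \cite{Luo}, the automorphism group of the complex of curves $C(S)$ is $\Gamma^*$. McCarthy and Papadopoulos \cite{MP} proved the same for the complex of domains, up to an explicit group of exchanges. Results of this kind are instances of Ivanov's metaconjecture \cite{Iv3}, which predicts that $\Gamma^*$ is the automorphism group of every sufficiently rich object naturally associated to $S$.

Among the principal objects in question are the normal subgroups $N$ of $\Gamma^*$. One calls $N$ \emph{geometric} if conjugation identifies $\Gamma^*$ with $\Aut(N)$ and with the abstract commensurator $\Comm(N)$. Outside low genus, the Torelli group \cite{FI} and the Johnson kernel \cite{BM1} of a closed surface are geometric. Brendle and Margalit \cite{BM2}, working with subcomplexes of the complex of domains, showed that $N$ is geometric whenever it has a nontrivial element supported, roughly, on less than a third of the closed surface $S$. McLeay \cite{McL} extended their theorem to surfaces with punctures. Some hypothesis is needed, since there are normal subgroups which are infinitely generated free groups \cite{DGO} or right-angled Artin groups \cite{CMM}.

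All of the positive results start from commuting elements of $N$. We replace this topological hypothesis by an intrinsic one, finite generation.

\begin{thm}\label{thm:main}
Suppose that $S$ is closed of genus $g\geq 4$. Let $N$ be a nontrivial finitely generated normal subgroup of $\Gamma^*$. Then conjugation gives a commutative diagram of exact sequences
\[
\begin{array}{ccccccccc}
1&\longrightarrow&N&\longrightarrow&\Gamma^*&\longrightarrow&\Gamma^*/N&\longrightarrow&1\\
&&\simeq\big\downarrow&&\simeq\big\downarrow&&\simeq\big\downarrow&&\\
1&\longrightarrow&\Inn(N)&\longrightarrow&\Aut(N)&\longrightarrow&\Out(N)&\longrightarrow&1
\end{array}
\]
and an isomorphism $\Gamma^*\to\Comm(N)$. No other normal subgroup of $\Gamma^*$ is isomorphic to $N$.
\end{thm}

For finitely generated normal subgroups of $\Gamma^*$ in genus at least four, this solves Farb's problem of computing abstract commensurators \cite[Problem 2.2]{Fa}. For the same subgroups it proves the conjecture of \cite{BM2} that a normal subgroup either has automorphism group $\Gamma^*$ or is virtually an infinitely generated right-angled Artin group.

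Farb asked about the classification of finitely generated normal subgroups \cite[Question 2.8]{Fa}, and they have turned out to be more varied than expected \cite{EH,CEP}. The known examples do have elements of small support. However, we know of no argument that produces even one nontrivial reducible element in an arbitrary such subgroup, and our proof does not produce one.

Theorem \ref{thm:main} rests on a result that holds on every nonexceptional surface.

\begin{thm}\label{thm:general}
Let $N_1$ and $N_2$ be finitely generated subgroups of $\Gamma^*$ whose normalizers have finite index. Suppose that $N_1$ is one-ended and is not virtually the fundamental group of a closed surface. Then every isomorphism $N_1\to N_2$ is conjugation by a unique element of $\Gamma^*$.
\end{thm}

Neither exclusion can be dropped, as the subgroups of finite index in point-pushing groups show. The hypothesis $g\geq 4$ in Theorem \ref{thm:main} is used only to rule out these two cases. We do not know whether it can be weakened to $g\geq 3$.

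Our starting point is Paulin's method \cite{Pa} of turning a sequence of automorphisms into an action on a tree. For homomorphisms to mapping class groups, the closest earlier results are the finiteness theorem of Dahmani and Fujiwara \cite{DF} for purely pseudo-Anosov subgroups, and the theorem of Behrstock, Dru\c{t}u and Sapir \cite{BDS} that a finitely generated group with infinitely many conjugacy classes of such homomorphisms virtually acts nontrivially on an $\R$-tree; see also \cite{GH}. An action on a tree is not in itself a contradiction, since the Torelli group maps onto $\Z$. We need two further results. The first is that $N$ cannot split over a reducible subgroup. The second is that the edge groups of the limiting trees, when they do not lead to cyclic splittings, become reducible after a single automorphism of $N$ is applied. This requires an argument because $N$ need not be finitely presented.

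The paper is organized as follows.

Sections 2 and 3 collect the facts on surfaces and on trees that we use.

In Section 4, we exclude certain actions on trees with cyclic stabilizers. In Section 5, we exclude splittings over reducible subgroups.

In Section 6, we describe sequences of mapping classes by finite chains of moves supported on domains. In Section 7, we use these chains to recognize reducible stabilizers.

In Section 8, we show that the geometric automorphisms have finite index in $\Aut(N)$.

In Section 9, we show that on a closed surface of genus at least four, a nontrivial finitely generated normal subgroup is one-ended and is not virtually a surface group.

Section 10 contains the proofs of Theorems \ref{thm:main} and \ref{thm:general}.

\section{Preliminaries on surfaces}

Curves are simple and essential. Curves and subsurfaces are taken up to isotopy, and $T_c$ denotes the Dehn twist about $c$. We use the word \emph{domain} as in \cite{MP}, for a connected subsurface whose boundary components are essential or lie in $\partial S$, except that we admit $S$ itself and discard pairs of pants. By $\partial Y$ we mean the set of essential boundary curves of $Y$. An annulus about a curve of $\partial Y$ is both contained in $Y$ and disjoint from $Y$. The \emph{complexity} of $Y$ is the number of curves in a pants decomposition of $Y$, and is zero for an annulus.

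Let $C(Y)$ be the curve graph of $Y$, with the conventions of \cite{MM2} in complexity zero and one. A curve \emph{crosses} $Y$ if it cannot be made disjoint from $Y$. It then has a projection to $C(Y)$. The distance between the projections of two curves is bounded in terms of their intersection number. We fix a base curve $c_0$ and write $d$ for the metric on $C(S)$.

We fix a normal subgroup $\Gamma_0\subset\Gamma$ of finite index in $\Gamma^*$ with the following two properties.

\begin{enumerate}
\item[(P1)] The group $\Gamma_0$ acts trivially on $H_1(S;\Z/3)$. By \cite{Iv1}, it is therefore torsion-free. An element of $\Gamma_0$ that preserves a system of curves preserves each of its curves and each complementary component, and induces on each component a class that is trivial or of infinite order. A nontrivial subgroup of $\Gamma_0$ without pseudo-Anosov elements has a nonempty canonical reduction system, which is preserved by its normalizer.
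\item[(P2)] If $Y\neq Y'$ are domains in the same $\Gamma_0$-orbit, then $\partial Y$ crosses $Y'$ and $\partial Y'$ crosses $Y$ \cite[\S5]{BBF}.
\end{enumerate}

A subgroup of $\Gamma_0$ is \emph{reducible} if it fixes a curve. Since $\Gamma_0$ is torsion-free, the curves fixed by a nontrivial element of $\Gamma_0$ form a set of diameter at most $2$.

By (P1), a nontrivial subgroup of $\Gamma_0$ whose normalizer has finite index contains a pseudo-Anosov element, and hence two independent ones. Its centralizer in $\Gamma^*$ is trivial. Indeed, this centralizer is finite and has a normalizer of finite index, so it commutes with a power of every twist and fixes every curve.

We also use the following results.

\begin{enumerate}
\item[(P3)] Every isomorphism between subgroups of finite index in $\Gamma^*$ is conjugation by an element of $\Gamma^*$ \cite{Iv2,Ko}.
\item[(P4)] For nonannular $Y$, the graph $C(Y)$ is hyperbolic, and the loxodromic classes are the pseudo-Anosov ones \cite{MM1}. The mapping class group of $Y$ acts acylindrically on $C(Y)$ \cite{Bo}; for the Farey graph this is elementary.
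\item[(P5)] If $\partial Y$ crosses $Y'$ and $\partial Y'$ crosses $Y$, then every marking projects uniformly close to $\partial Y'$ in $C(Y)$ or uniformly close to $\partial Y$ in $C(Y')$ \cite{Be}.
\item[(P6)] Given three markings, there is a marking whose projection to each $C(Y)$ is uniformly close to a center of the triangle formed by their projections \cite{BeM}.
\item[(P7)] The complement of any ball in $C(S)$ is connected \cite[Theorem 1.1]{Wr}; see also \cite{RS}.
\end{enumerate}

We fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Limits, the notation $o(\cdot)$ and the words ``almost all'' refer to $\omega$. In an ultraproduct of metric spaces, a \emph{galaxy} is a class of points at finite distance from one another. The following lemma is standard.

\begin{lem}\label{lem:acyl}
Let $Y$ be nonannular, and let $x_k,y_k\in C(Y)$ be at distance $\lambda_k\to\infty$. Let $f_k,h_k$ be mapping classes of $Y$ that move $x_k$ and $y_k$ by $o(\lambda_k)$, with $f_k$ of infinite order. Then, for almost all $k$, the class $f_k$ is pseudo-Anosov and $h_k$ commutes with a nontrivial power of $f_k$.
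\end{lem}

\begin{proof}
Choose $\epsilon$ large compared with the hyperbolicity constant. By acylindricity, there is $J$ such that at most $J$ classes move two sufficiently distant points by at most $\epsilon$. Any fixed word in $f_k$ and $h_k$ acts on the middle third of $[x_k,y_k]$ as a translation along this geodesic, up to an error that is small compared with $\epsilon$.

The commutators $[f_k^i,h_k]$, $0\leq i\leq J$, therefore move the middle third by at most $\epsilon$. Two of them coincide, which gives the second assertion. The classes $f_k^i$, $0\leq i\leq J$, are distinct, so one of them translates the middle third by more than $\epsilon/2$. This class is loxodromic.
\end{proof}

\begin{defn}
Let $G$ have finite index in $\Gamma_0$, and let $N$ be a nontrivial normal subgroup of $G$. A nonannular domain $Y$ is \emph{active} if some element of $N$ preserves $Y$ and induces a nontrivial class on it. All other domains, including all annuli, are \emph{inert}. An active domain $Y$ is \emph{faithful} if every nontrivial element of $N$ preserving $Y$ induces a nontrivial class on $Y$.
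\end{defn}

These properties depend only on the $G$-orbit of $Y$. Note that an element of $N$ that induces the trivial class on $Y$ commutes with every class supported in $Y$.

\begin{lem}\label{lem:active}
If $Y$ is active, then $N$ contains an element that is supported in $Y$ and nontrivial on $Y$. Every domain containing $Y$ is active.
\end{lem}

\begin{proof}
By (P1), some $n\in N$ preserves $Y$ and moves a curve $c$ of $Y$. Choose $m>0$ with $T_c^m\in G$. Then $[n,T_c^m]=T_{nc}^mT_c^{-m}$ lies in $N$, is supported in $Y$, and is nontrivial on every domain containing $Y$.
\end{proof}

\section{Preliminaries on trees}

A \emph{tree} is simplicial unless it is called an $\R$-tree, and we subdivide edges to avoid inversions. Stabilizers of arcs are pointwise stabilizers. We need the following special cases of two structure theorems.

\begin{thm}[{Guirardel \cite[Main Theorem]{Gu}}]\label{thm:rips}
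Let a finitely generated group act minimally and nontrivially on an $\R$-tree. Suppose that ascending chains of arc stabilizers terminate, and that each arc stabilizer is finitely generated and is not conjugate to a proper subgroup of itself. Then either the group splits over the stabilizer of an arc or of an infinite tripod, or the $\R$-tree is a graph of actions in which each vertex action is of one of the following kinds:
\begin{enumerate}
\item simplicial;
\item modulo its kernel, dual to an arational measured foliation on a compact $2$-orbifold;
\item an action on a line with dense orbits.
\end{enumerate}
\end{thm}

\begin{thm}[{Guirardel and Levitt \cite[Theorem 8.7 and Corollary 9.1]{GL}}]\label{thm:jsj}
Let $N$ be finitely generated, torsion-free and one-ended. Let $\mathcal H$ be the family of those commensurators of infinite cyclic subgroups that are not cyclic. There is a minimal $N$-tree $J$ with infinite cyclic edge stabilizers, invariant under $\Aut(N)$, in which the members of $\mathcal H$ are elliptic, and which has the following property. If $J$ is a point and $N$ splits over a cyclic subgroup relative to $\mathcal H$, then $N$ commensurates an infinite cyclic subgroup or is a closed surface group.
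\end{thm}

Here $J$ is the collapsed tree of cylinders, for commensurability, of a cyclic JSJ tree relative to $\mathcal H$. The cited results require that commensurators of cyclic subgroups be small in the trees considered. This holds because each of them is cyclic or elliptic.

\section{Actions on trees with cyclic stabilizers}

From here through Section 8, \emph{$G$ has finite index in $\Gamma_0$, and $N$ is a finitely generated normal subgroup of $G$ that is one-ended and is not a closed surface group}. We fix finite symmetric generating sets $F$ of $N$ and $F_G$ of $G$.

A \emph{labelling} of an $N$-tree is an equivariant map $e\mapsto c(e)$ from its edges to curves. A labelling exists exactly when the edge stabilizers are reducible.

\begin{lem}\label{lem:separation}
Let $T$ be a labelled $N$-tree, and let $v$ be an $N$-equivariant map from $G$ to the vertices of $T$. Suppose that there is $D$ such that, for all $g\in G$ and $s\in F_G$, every edge of $[v(g),v(gs)]$ has its label within $D$ of $gc_0$. Then $N$ fixes a vertex of $T$.
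\end{lem}

\begin{proof}
The group $G$ acts on $C(S)$ with finitely many orbits of edges and with finitely generated vertex stabilizers. Hence there is $D_1$ with the following property: given a path from $gc_0$ to $hc_0$ in $C(S)$, there is a path from $g$ to $h$ in the Cayley graph of $G$ such that $uc_0$ is within $D_1$ of the given path for each of its vertices $u$.

Let $e$ be an edge of $T$. By (P7), the vertices $v(g)$ with $d(gc_0,c(e))>D+D_1$ all lie on the same side of $e$. Orient $e$ toward that side. This orientation is $N$-invariant, and any two edges point toward a common vertex $v(g)$. So $N$ fixes a vertex or an end of $T$.

If $N$ fixes an end, every element of $[N,N]$ fixes an edge, and hence a curve. This is impossible, because $[N,N]$ is nontrivial and normal in $G$.
\end{proof}

\begin{defn}
An infinite cyclic subgroup of $N$ is \emph{isolated} if its commensurator in $N$ is cyclic.
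\end{defn}

This notion is invariant under $\Aut(N)$. A pseudo-Anosov element generates an isolated subgroup.

\begin{prop}\label{prop:cyclic}
The group $N$ does not split over an isolated subgroup.
\end{prop}

\begin{proof}
Suppose that it does. The edge group has finite index in its commensurator. So, for each $h\neq 1$, only finitely many edges of the Bass--Serre tree are fixed by nontrivial powers of $h$. If $h$ is elliptic, the commensurator of $\langle h\rangle$ therefore preserves a finite subtree. If $h$ is hyperbolic, this commensurator acts faithfully on the axis of $h$ and is cyclic. Thus the splitting is relative to $\mathcal H$.

It follows that the tree $J$ of Theorem \ref{thm:jsj} is not a point. It is not a line, since $N$ contains a nonabelian free group. By invariance, the action of $N$ on $J$ extends to $G$. Collapse all but one $G$-orbit of edges, and let $e$ be a remaining edge. The stabilizer $G_e$ normalizes the infinite cyclic group $N_e$.

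Suppose that $N_e$ is reducible. Then so is $G_e$, by (P1), and the tree has a $G$-equivariant labelling. Lemma \ref{lem:separation}, applied to an orbit map of $G$, gives a contradiction.

Suppose that $N_e$ is generated by a pseudo-Anosov element. Then $N_e$ has finite index in $G_e$. Also $NG_e$ has finite index in $G$, because $N$ has finitely many orbits of edges. So $N$ has finite index in $G$ and contains a nontrivial power of every twist. Such a power lies in a member of $\mathcal H$ and fixes no edge, so it fixes exactly one vertex. Commuting powers fix the same vertex. Since $C(S)$ is connected, they all fix the same vertex, which is then fixed by $N$. This is again a contradiction.
\end{proof}

\begin{prop}\label{prop:real}
If $N$ acts on an $\R$-tree and every arc stabilizer is trivial or isolated, then $N$ fixes a point.
\end{prop}

\begin{proof}
Otherwise, Theorem \ref{thm:rips} applies to the minimal subtree. By one-endedness and Proposition \ref{prop:cyclic}, $N$ does not split over a subgroup fixing an arc. So the $\R$-tree is a graph of actions with a nondegenerate vertex action of kind (2) or (3). Its vertex group $V$ is not cyclic, so it normalizes no isolated subgroup. The kernel of this vertex action is therefore trivial.

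In case (3), the torsion-free group $V$ is abelian and acts freely on its line. Then $N=V$ or $N$ splits over the trivial group, and both are false.

In case (2), $V$ is the fundamental group of a compact surface, and $N$ splits over the subgroup generated by a two-sided essential curve on that surface. This element is hyperbolic, with axis in the vertex tree of $V$. The commensurator of the subgroup preserves the axis, so it lies in $V$ and is cyclic. This contradicts Proposition \ref{prop:cyclic}.
\end{proof}

\section{Actions on trees with reducible stabilizers}

\begin{thm}\label{thm:reducible}
If $N$ acts on a tree $T$ with reducible edge stabilizers, then $N$ fixes a vertex.
\end{thm}

\begin{proof}
Choose a labelling $c$. For $g\in G$, let $T_g$ be the tree $T$ with the action $n\cdot y=gng^{-1}y$ and the labelling $e\mapsto g^{-1}c(e)$. We construct a map $v$ as in Lemma \ref{lem:separation}.

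Call a segment \emph{small} if the labels of its edges form a set of diameter at most $2$. A segment fixed by a nontrivial element is small. Let $\hat d(y,z)$ be the least number of small segments whose concatenation is $[y,z]$. This is an invariant metric on the vertices, and it is additive along segments up to an error of $1$.

\smallskip
\emph{Step 1. The numbers $\lambda(g)=\min_y\max_{a\in F}\hat d(y,a\cdot y)$, computed in $T_g$, are bounded.}

Suppose that $\lambda_k=\lambda(g_k)\to\infty$. The limit of the spaces $(T_{g_k},\hat d/\lambda_k)$, based at minimizing vertices, is an $\R$-tree on which $N$ has no fixed point.

Let $n\neq1$ fix an arc, represented by segments $I_k$. After subsegments of $\hat d$-length $o(\lambda_k)$ are removed from its ends, $I_k$ lies in the fixed set or in the axis of $n$ in $T_{g_k}$. What remains is not small. So $n$ is hyperbolic, and its fundamental domains have $\hat d$-length $o(\lambda_k)$. The commensurator of $\langle n\rangle$ acts faithfully on the axis, which contains a segment that is not small, and so it is cyclic.

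If $m$ fixes the same arc, then $[n,m]$ fixes all of $I_k$ except subsegments of $\hat d$-length $o(\lambda_k)$ at its ends. Hence $[n,m]=1$. Thus every nontrivial arc stabilizer is isolated, contrary to Proposition \ref{prop:real}.

\smallskip
Call a vertex $y$ \emph{$D$-good for $g$} if, in $T_g$, all edges of the segments $[y,a\cdot y]$, $a\in F$, have labels within $D$ of $c_0$.

\smallskip
\emph{Step 2. There is $D$ such that every $g\in G$ has a $D$-good vertex.}

Suppose that $g_k$ has no $k$-good vertex. Choose $y_k$ realizing $\lambda(g_k)$. In the ultraproduct of the trees $T_{g_k}$, let $y=(y_k)$, and let $T_0$ be the union of the segments $[n\cdot y,n'\cdot y]$ with $n,n'\in N$. The edges of $T_0$ have labels in the ultrapower of $C(S)$.

Declare two edges of $T_0$ equivalent if all labels on the segment that they span lie in one galaxy. Call the subtrees spanned by the classes \emph{pieces}. Two pieces share at most one vertex. By Step 1, each segment of $T_0$ is covered by finitely many pieces. So the incidence graph $\Theta$ of the vertices of $T_0$ and the pieces is an $N$-tree.

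Call a piece \emph{near} if its labels lie in the galaxy of $c_0$, and \emph{far} otherwise. Both kinds are $N$-invariant. The stabilizer of a far piece preserves two distinct galaxies. By Lemma \ref{lem:acyl}, it is trivial or generated by a pseudo-Anosov element.

Collapse all edges of $\Theta$ that are incident to near pieces. By Proposition \ref{prop:real}, $N$ fixes a vertex of the resulting tree, and this vertex is not a far piece. So there is a vertex $z=(z_k)$ of $T_0$ such that each $[z,a\cdot z]$ lies in the union of the near pieces. Then there is a finite $D$ such that $z_k$ is $D$-good for $g_k$ for almost all $k$, a contradiction.

\smallskip
\emph{Step 3. For each $D'$ there is $D''$ such that, if $y$ and $z$ are $D'$-good for $g$, then all labels on $[y,z]$ in $T_g$ are within $D''$ of $c_0$.}

Let $e$ be an edge of $[y,z]$ whose label is farther than $D'$ from $c_0$, and let $a\in F$. Then $e$ lies in neither $[y,a\cdot y]$ nor $[z,a\cdot z]$. So it lies in $[a\cdot y,a\cdot z]$, with the same orientation as in $[y,z]$. Hence $a^{-1}\cdot e$ lies in $[y,z]$, and it is obtained by shifting $e$ along $[y,z]$ by an amount that does not depend on $e$.

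Choose $a,b\in F$ that do not commute. If the label of $e$ is far enough from $c_0$, we may apply the four letters of $[a,b]$ in turn, and the shifts cancel. So $[a,b]$ fixes $e$ and its label. The curves fixed by $[a,b]$ form a bounded set that does not depend on $g$. This proves the claim.

\smallskip
If $y$ is $D$-good for $g$, then $ny$ is $D$-good for $ng$. So we can choose $D$-good vertices $v(g)$ equivariantly. Writing each $s^{-1}as$, for $s\in F_G$ and $a\in F$, as a word in $F$, we see that $v(gs)$ is $D'$-good for $g$, with $D'$ independent of $g$. Step 3 and Lemma \ref{lem:separation} complete the proof.
\end{proof}

\section{Charts and moves}

In this section and the next two, sequences are indexed by a set $K\in\omega$. To \emph{shrink} $K$ is to replace it by a smaller member of $\omega$. Two sequences are \emph{equal} if they agree for every $k\in K$, and \emph{equal in the limit} if they agree for almost all $k$. The difference between these notions is the subject of Section 7. A \emph{limit curve} or \emph{limit domain} is a sequence of curves or domains up to equality in the limit. For a limit domain $Z$, we write $C(Z)$ for the ultraproduct of the graphs $C(Z_k)$. There are finitely many $G$-orbits of domains, so each limit domain belongs to one of them.

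\begin{defn}
Regard $G$ as the group of constant sequences in $G^K$. A \emph{chart} is a coset $U=uG$ with $u\in G^K$. A sequence of curves or domains is \emph{constant in $U$} if it is the image under $u$ of a constant sequence. For a limit domain $Z$, we denote by $U(Z)$ the galaxy of $C(Z)$ containing the projections of all curves that are constant in $U$ and cross $Z$.
\end{defn}

Two sequences that are constant in the same chart have the same mutual position for every $k$. In particular, if they are equal in the limit, then they are equal.

For distinct limit domains $Y,Y'$ in the same orbit, let $\rho_Y(Y')$ be the galaxy of $C(Y)$ containing the projection of $\partial Y'$. By (P2) and (P5), every chart $U$ satisfies
\begin{equation}\label{eq:consistent}
U(Y)=\rho_Y(Y')\quad\text{or}\quad U(Y')=\rho_{Y'}(Y).
\end{equation}
By (P6), any three charts $U_1,U_2,U_3$ have a \emph{median}: a chart $U$ such that $U(Z)=U_i(Z)$ whenever $U_i(Z)=U_j(Z)$ with $i\neq j$.

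\begin{defn}
A \emph{move} from $U$ is a pair $(Y,w)$, where $Y$ is a sequence of domains that is constant in $U$, and $w\in G^K$ has each $w_k$ supported in $Y_k$. The move ends at the chart $wU$, and $Y$ is its \emph{wall}. The move is \emph{long} if $(wU)(Y)\neq U(Y)$, and \emph{short} otherwise. A \emph{path} is a finite chain of moves. It is \emph{reduced} if its moves are long and its walls are pairwise distinct in the limit.
\end{defn}

The wall $Y$ is also constant in $wU$. Consecutive moves with disjoint walls can be interchanged. Moreover,
\begin{equation}\label{eq:local}
(wU)(Z)=U(Z)\quad\text{unless $Z\subset Y$ in the limit.}
\end{equation}
To see this, add to $\partial Y$ finitely many curves that are constant in $U$ and fill the complement of $Y$. These curves are fixed by $w$, and one of them crosses $Z$ if $Z\not\subset Y$.

\begin{lem}\label{lem:short}
After shrinking $K$, a short move with wall $Y$ can be replaced by a path, possibly empty, whose walls are properly contained in $Y$.
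\end{lem}

\begin{proof}
We may assume that the move $(Y,w)$ starts at the chart $G$. If $Y$ is an annulus, then $w$ is a sequence of twists with bounded exponents. After shrinking $K$ it is constant, and $wG=G$.

Otherwise, let $G_Y$ be the group of elements of $G$ supported in $Y$. It has finitely many orbits of edges in $C(Y)$, and the $w_k$ move a vertex of $C(Y)$ a bounded distance. So $w_k$ is a product of boundedly many elements of $G_Y$, each taken from a fixed finite set or from the stabilizer of one of finitely many curves $c$. Such a stabilizer contains with finite index the product of the commuting groups $G_{Y'}$, where $Y'$ ranges over the domains obtained by cutting $Y$ along $c$ and the annuli about $c$ and $\partial Y$.

After shrinking $K$, the sequence $w$ is therefore a finite product of constant elements of $G_Y$ and of sequences supported in fixed domains $Y'\subsetneq Y$. The partial products give the required path.
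\end{proof}

\begin{lem}\label{lem:reduced}
Consider a reduced path from $U$ to $U'$.
\begin{enumerate}
\item If $Z$ is a wall that is maximal under inclusion, then $U(Z)\neq U'(Z)$. Every limit domain at which $U$ and $U'$ differ is contained in a wall.
\item Let $c$ and $c'$ be sequences of curves that are constant in $U$ and $U'$, respectively, and are equal in the limit. Then $c$ crosses no wall, $c$ is constant in every chart of the path, and $c=c'$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{eq:local}. If $c$ crossed a wall in the limit, it would cross a maximal wall $Z$. Then $U(Z)$ and $U'(Z)$ would both contain its projection, contrary to (1).

Since $c$ and the first wall are constant in $U$, they are disjoint for every $k$. So the first move fixes $c$, and $c$ is constant in the next chart. Continuing, we find that $c$ is constant in $U'$, and hence that $c=c'$.
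\end{proof}

\begin{lem}\label{lem:exists}
After shrinking $K$, any two given charts are joined by a reduced path.
\end{lem}

\begin{proof}
They are joined by a single move with wall $S$. Among all paths joining them, over all shrinkings of $K$, choose one that minimizes lexicographically the numbers of walls of each complexity, beginning with the largest. By Lemma \ref{lem:short}, its moves are long.

If it is not reduced, choose two moves whose walls are equal in the limit and which are as close together as possible. After shrinking $K$, both have the same wall $Y$. The path between them is reduced. By Lemma \ref{lem:reduced}(2), applied to $\partial Y$, each wall of that path is contained in $Y$ or disjoint from $Y$. By interchanging moves, we can make the two chosen moves and the intermediate moves inside $Y$ consecutive. We then combine them into one move with wall $Y$, contradicting minimality.
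\end{proof}

\section{Recognizing reducible stabilizers}

We now fix a sequence $(\varphi_k)$ of automorphisms of $N$. An element $n\in N$ acts on sequences, charts and moves through $(\varphi_k(n))\in G^K$, and we write $nY$, $nU$ and $n(Y,w)$ for the images. For a limit domain $Y$, we put
\[
\Stab(Y)=\{n\in N:\varphi_k(n)Y_k=Y_k\text{ for almost all }k\}.
\]
This group need not be finitely generated. So it is not clear that there is any $k$ for which all of $\varphi_k(\Stab(Y))$ preserves $Y_k$.

\begin{prop}\label{prop:unfaithful}
If the limit domain $Y$ is active and not faithful, then $\Stab(Y)$ is reducible.
\end{prop}

\begin{proof}
Let $L_k\neq1$ be the group of elements of $N$ that preserve $Y_k$ and are trivial on it. By Lemma \ref{lem:active}, each element of $L_k$ lies in a subgroup of $N$ isomorphic to $\Z^2$. So $\varphi_k^{-1}(L_k)$ contains no pseudo-Anosov element. Each $n\in\Stab(Y)$ normalizes $\varphi_k^{-1}(L_k)$ for some $k$, and so is not pseudo-Anosov, by (P1). By (P1) again, $\Stab(Y)$ is reducible.
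\end{proof}

\begin{defn}
A $G$-orbit $\bY$ of domains is \emph{bounded at the chart $U$} if $(nU)(Z)=U(Z)$ for all $n\in N$ and all limit domains $Z$ in $\bY$.
\end{defn}

\begin{prop}\label{prop:inert}
Suppose that every active orbit is bounded at $U$. After shrinking $K$, the following holds. If $a\in F$ and $Z$ is maximal among the limit domains at which $U$ and $aU$ differ, then $\varphi_k(\Stab(Z))$ is reducible for every $k\in K$.
\end{prop}

\begin{proof}
For each $a\in F$, choose a reduced path $p_a$ from $U$ to $aU$. By Lemma \ref{lem:reduced}(1), its maximal walls are the domains $Z$ of the statement. They are inert by hypothesis, so all its walls are inert by Lemma \ref{lem:active}. We first subdivide these paths so that moves with the same wall can be combined.

\smallskip
\emph{Step 1. Traces.}

Let $Y$ be nonannular and constant in a chart $V$. The \emph{trace} of $V$ on $Y$ is the set of limit curves in $C(Y)$ that are constant in $V$. It lies in the galaxy $V(Y)$, and a move $(Y,w)$ changes a trace $\gamma$ to $w\gamma$. If $Y$ is inert, then $\Stab(Y)$ fixes every trace on $Y$.

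Any two traces on $Y$ differ by a sequence in $G^K$ supported in $Y$. Indeed, we may write the two charts as $uG$ and $u'G$ with $u^{-1}Y=u'^{-1}Y=Y_0$ constant. The image of $G_{Y_0}$ has finite index in the mapping class group of $Y_0$. So, for almost all $k$, the restriction of $u_k^{-1}u'_k$ to $Y_0$ is that of some $z_k\in G_{Y_0}$ multiplied on the right by a fixed class. Then $uzu^{-1}$ carries the first trace to the second.

\smallskip
\emph{Step 2. Normalizing the paths.}

We treat the positive complexities in decreasing order. At each stage we may assume, by Lemma \ref{lem:short}, that the moves of the given complexity are long. For each $N$-orbit of limit domains that occurs among their walls, choose one wall $Y$. After shrinking $K$, each of these moves has the form $n(Y,w)$ for a chosen $Y$.

Finitely many traces on $Y$ occur at the ends of the moves $(Y,w)$ so obtained. From each galaxy that they meet, select one of them, and call the selected traces $\gamma_1,\dots,\gamma_r$. Choose $t_1,\dots,t_r\in G^K$, supported in $Y$, with $t_i\gamma_1=\gamma_i$. By Step 1, each $(Y,w)$ factors as a short move ending at some trace $\gamma_i$, followed by a move $(Y,t_jt_i^{-1})$ with $j\neq i$, followed by a short move. We replace the short moves using Lemma \ref{lem:short}. This creates only inert walls of smaller complexity.

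At the end, we delete the short annular moves. The remaining annular moves are sequences of powers of twists. Their exponent sequences, together with the constants, generate a finitely generated subgroup $\Lambda$ of $\Z^K$. The elements of $\Lambda$ that vanish in the limit form a finitely generated group. So we may shrink $K$ until all of them vanish. We have shrunk $K$ finitely many times, and we now keep it fixed.

Call a move \emph{normal} if it is of one of the following two kinds:
\begin{enumerate}
\item[(i)] a long annular move with exponent sequence in $\Lambda$;
\item[(ii)] a move $n(Y,t_jt_i^{-1})$, with $n\in N$, $Y$ a chosen wall and $i\neq j$, starting at a chart whose trace on $nY$ is $n\gamma_i$.
\end{enumerate}
Normal moves are long, and their reverses and $N$-translates are normal. The new paths $p_a$ consist of normal moves and pass through all the charts of the old ones.

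\smallskip
\emph{Step 3. Suppose that $V$ and $V'$ are joined by a path of normal moves. Let $c$ and $c'$ be sequences of curves that are constant in $V$ and $V'$, respectively, and are equal in the limit. Then $c=c'$.}

For a reduced path this is Lemma \ref{lem:reduced}(2). So it suffices to shorten a path that is not reduced, keeping its ends and keeping its moves normal.

Choose two moves $(X,w)$ and $(X',w')$, in this order, whose walls are equal in the limit and which are as close together as possible. The path $q$ between them is reduced. By Lemma \ref{lem:reduced}(2), $\partial X$ crosses no wall of $q$. Hence the moves of $q$ preserve $X$, the sequence $X$ is constant in all charts of $q$, and $X=X'$.

Suppose that $X$ is an annulus. Then it is disjoint from all walls of $q$, and we slide the first move past $q$. This keeps the moves normal, because a move does not change traces on a domain disjoint from its wall. The two moves now combine to an annular move with exponent sequence $m\in\Lambda$. If this move is long, it is normal. If it is short, then $m$ is constant in the limit, and hence constant by the choice of $K$. In that case the move does not change the chart, and we delete it.

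Suppose that $X$ is not an annulus. Write the two moves as $n(Y,t_jt_i^{-1})$ and $n'(Y,t_lt_{j'}^{-1})$. No wall of $q$ contains $X$. By \eqref{eq:local}, the traces $n\gamma_j$ and $n'\gamma_{j'}$ lie in the same galaxy. Since $n^{-1}n'\in\Stab(Y)$ fixes all traces on $Y$, we get $j=j'$, and the two ends of $q$ have the same trace on $X$. The curves of this trace fill $X$, and by Lemma \ref{lem:reduced}(2) they cross no wall of $q$. So all walls of $q$ are disjoint from $X$, and again we slide the first move past $q$.

Now $X=X'$ means that $\varphi_k(n^{-1}n')\in N$ preserves the inert domain $Y_k$ for \emph{every} $k\in K$. It therefore commutes with the $k$th terms of $t_1,\dots,t_r$. So the two moves combine to $n(Y,t_lt_i^{-1})$, which is normal if $l\neq i$ and trivial if $l=i$. This proves Step 3.

\smallskip
Finally, let $Z$ be as in the statement. Since $S$ is active, $Z\neq S$. A curve $c$ of $\partial Z$ is constant in some chart $V$ of $p_a$. Let $n\in\Stab(Z)$. By (P1), $nc$ and $c$ are equal in the limit. The charts $V$ and $nV$ are joined by a path of normal moves, made from translates of the paths $p_{a'}$, $a'\in F$. By Step 3, $\varphi_k(n)c_k=c_k$ for every $k\in K$.
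\end{proof}

\section{Automorphisms of $N$ are virtually geometric}

We keep the sequence $(\varphi_k)$ and look for a chart at which all orbits are bounded.

\begin{lem}\label{lem:faithful}
Let $Y$ be a faithful limit domain, possibly $S$. Suppose that $\Stab(Y)$ acts, through the $\varphi_k$, on an $\R$-tree obtained as a limit of the graphs $C(Y_k)$ with metrics divided by $\lambda_k\to\infty$. Then every arc stabilizer is trivial or isolated in $N$.
\end{lem}

\begin{proof}
Let $n\neq1$ fix an arc. By faithfulness and Lemma \ref{lem:acyl}, $\varphi_k(n)$ is pseudo-Anosov on $Y_k$ for almost all $k$, and every element fixing the arc commensurates $\langle n\rangle$. The commensurator of $\langle\varphi_k(n)\rangle$ in $N$ preserves the canonical reduction system of $\varphi_k(n)$, and hence preserves $Y_k$. By faithfulness, it embeds in the commensurator of a pseudo-Anosov cyclic group on $Y_k$. So it is virtually cyclic and torsion-free, and hence cyclic. Since $\varphi_k$ is an automorphism, $\langle n\rangle$ is isolated.
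\end{proof}

\begin{lem}\label{lem:top}
There is a chart at which the orbit $\{S\}$ is bounded.
\end{lem}

\begin{proof}
Choose a curve $x_k$ that minimizes $\lambda_k=\max_{a\in F}d(x_k,\varphi_k(a)x_k)$. If $\lambda_k\to\infty$, then $N$ acts without a fixed point on the limit of the spaces $(C(S),x_k,d/\lambda_k)$. This contradicts Lemma \ref{lem:faithful} and Proposition \ref{prop:real}. So we may take a chart in which $(x_k)$ is constant, after shrinking $K$.
\end{proof}

List the active orbits in order of decreasing complexity, followed by the inert orbits in order of decreasing complexity. By Lemma \ref{lem:active}, if $Y\subsetneq Z$, then the orbit of $Z$ precedes the orbit of $Y$.

\begin{prop}\label{prop:step}
Let $\bY\neq\{S\}$ be an orbit, and suppose that all earlier orbits are bounded at a chart $U$. Then there is a chart at which $\bY$ and all earlier orbits are bounded.
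\end{prop}

\begin{proof}
Let $\cY$ be the set of limit domains in $\bY$ at which two charts of the orbit $NU$ differ. We may assume that $\cY$ is not empty. Two given charts of $NU$ differ at only finitely many members of $\cY$, since by Lemma \ref{lem:reduced}(1) each such member is a maximal wall of a reduced path joining them.

\smallskip
\emph{Step 1. A tree.}

The following construction is a degenerate case of that of \cite{BBF}. A \emph{state} is a function $o$ that assigns to each $Y\in\cY$ a galaxy of $C(Y)$, satisfies \eqref{eq:consistent}, and agrees with $U$ at all but finitely many $Y$. Each chart of $NU$ gives a state. Let $T$ be the bipartite graph on $\cY$ and the set of states in which $Y$ is joined to $o$ if $o(Y')=\rho_{Y'}(Y)$ for all $Y'\neq Y$. The group $N$ acts on $T$.

The edges at $Y$ correspond to the galaxies of $C(Y)$. Indeed, set $o(Y')=\rho_{Y'}(Y)$ for $Y'\neq Y$, and choose $o(Y)$ freely. Applying \eqref{eq:consistent} to a chart in which $Y$ is constant shows that $o$ satisfies \eqref{eq:consistent}. Choose $n$ with $(nU)(Y)\neq U(Y)$. If $U(Y')\neq\rho_{Y'}(Y)$, then two applications of \eqref{eq:consistent} give $(nU)(Y')=\rho_{Y'}(Y)\neq U(Y')$. This happens for only finitely many $Y'$, so $o$ is a state.

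We claim that $T$ is a tree. Along a path in $T$, the value of a state at $Y$ changes only when the path passes through $Y$. So $T$ has no embedded cycle.

Let $o\neq o'$ be states, and let $\Delta$ be the finite set on which they differ. For distinct $Y,Y'\in\Delta$, write $Y<Y'$ if $o(Y')=\rho_{Y'}(Y)$ and $o'(Y)=\rho_Y(Y')$. By \eqref{eq:consistent}, exactly one of $Y<Y'$ and $Y'<Y$ holds. If $Y<Y'<Y''$, then $\rho_{Y'}(Y)\neq\rho_{Y'}(Y'')$. Applying \eqref{eq:consistent} to a chart in which $Y''$ is constant, we get $\rho_Y(Y'')=\rho_Y(Y')=o'(Y)$, and so $Y<Y''$.

Let $Y$ be the least element of $\Delta$. Then $o(Y')=\rho_{Y'}(Y)$ for the other $Y'\in\Delta$. The same equality holds for $Y'\notin\Delta$, by \eqref{eq:consistent}, because one of $o(Y)$ and $o'(Y)$ differs from $\rho_Y(Y')$. So $o$ is joined to $Y$. Changing its value at $Y$ to $o'(Y)$ decreases $\Delta$. Hence $T$ is connected.

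\smallskip
\emph{Step 2. The group $N$ fixes a vertex of $T$.}

Every edge stabilizer lies in $\Stab(Y)$ for some $Y\in\cY$. If $\bY$ is active and not faithful, the claim follows from Proposition \ref{prop:unfaithful} and Theorem \ref{thm:reducible}.

Suppose that $\bY$ is inert. Then all active orbits are bounded at $U$. Each member of $\cY$ is a translate of a domain $Z$ as in Proposition \ref{prop:inert}. So some $\varphi_k$ carries all edge stabilizers to reducible groups. We apply Theorem \ref{thm:reducible} to the action composed with $\varphi_k^{-1}$.

Suppose that $\bY$ is faithful and that $N$ fixes no vertex. Let $T'$ be the minimal subtree, and let $Y\in\cY$ be a vertex of $T'$. Choose edges $e_1,\dots,e_r$ representing the $\Stab(Y)$-orbits of edges of $T'$ at $Y$, and choose points $y_1,\dots,y_r\in C(Y)$ in the corresponding galaxies. Since $N$ is finitely generated, $\Stab(Y)$ is generated by the stabilizers of the $e_i$ together with finitely many elements $h_j$; see \cite[\S1]{Gu}.

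Let $\lambda=(\lambda_k)$ be the largest of the distances from $y_1$ to the points $y_i$ and $h_jy_1$. It is infinite, since otherwise $T'$ would have only one edge at $Y$. So $\Stab(Y)$ acts on the $\R$-tree $R_Y$ obtained from the graphs $C(Y_k)$, based at $y_1$, by dividing the metrics by $\lambda_k$. The stabilizer of $e_i$ fixes the image of $y_i$.

Form a graph of actions over $T'$ with a copy of $R_Y$ at each vertex of the orbit $NY$ and a point at every other vertex, attaching $e_i$ at the image of $y_i$. An element that fixes an arc of the resulting $\R$-tree preserves some copy of $R_Y$ and fixes an arc in it. By Lemma \ref{lem:faithful} and Proposition \ref{prop:real}, $N$ fixes a point $q$.

The vertices of $T'$ whose vertex trees contain $q$ span an invariant subtree, which must be $T'$. So all attaching points are equal to $q$. But two attaching points in $R_Y$ are at distance $1$, by the choice of $\lambda$. This contradiction proves Step 2.

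\smallskip
\emph{Step 3. The new chart.}

Every $Y\in\cY$ has an infinite $N$-orbit. Otherwise $\Stab(Y)$ would be finitely generated and of finite index, and some $\varphi_k$ would carry it to a reducible subgroup of finite index in $N$. In particular, the fixed vertex is a state $o$. It is not the state of $U$, because $\cY$ is not empty.

Let $Y$ be the first vertex after $o$ on the segment from $o$ to the state of $U$. Choose $n_1,n_2,n_3\in N$ such that the $n_iY$ are distinct. The segments from $o$ to the states of the charts $n_iU$ meet only at $o$. So, at each member of $\cY$, at least two of these charts agree with $o$.

Their median therefore agrees with $o$ on $\cY$. It agrees with $U$ on the other limit domains in $\bY$ and on those in earlier orbits. All these values are $N$-invariant, so the median is the required chart.
\end{proof}

Since $N$ has trivial centralizer, conjugation embeds $G$ in $\Aut(N)$.

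\begin{thm}\label{thm:finite}
The group $G$ has finite index in $\Aut(N)$.
\end{thm}

\begin{proof}
Otherwise, choose the $\varphi_k$ so that the cosets $G\varphi_k$ are distinct. By Lemma \ref{lem:top} and Proposition \ref{prop:step}, all orbits are bounded at some chart $U=uG$. By Lemmas \ref{lem:exists} and \ref{lem:reduced}(1), after shrinking $K$, the charts $U$ and $aU$ are joined by the empty path for each $a\in F$. Thus $u_k^{-1}\varphi_k(a)u_k$ does not depend on $k\in K$. So the cosets $G\varphi_k$, $k\in K$, coincide, a contradiction.
\end{proof}

\section{Recognizing one-ended normal subgroups}

In this section, $S$ is closed of genus $g\geq4$, and $N\subset\Gamma_0$ is a nontrivial finitely generated normal subgroup of $\Gamma$. We no longer assume that $N$ is one-ended.

Suppose that $N$ has infinitely many ends. Since it is torsion-free, it is a free product of finitely many one-ended groups and a free group of finite rank. We call the conjugates of these one-ended groups \emph{factors}. A subgroup has \emph{finite Kurosh rank} if it is a free product of finitely many of its intersections with factors and of finitely many infinite cyclic groups. Its Kurosh rank is the number of nontrivial terms.

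The group $\Aut(N)$ permutes the factors and acts on the space $E$ of ends of $N$. The group $N$ has no finite orbit in $E$, and a nontrivial element of $N$ fixes at most two ends. The next two lemmas concern this situation. The first adapts Cooper's argument \cite{Co}.

\begin{lem}\label{lem:finiteends}
Let $\Lambda$ be a finitely generated group of automorphisms of $N$ that fixes no nontrivial element. Then $\Lambda$ fixes only finitely many ends.
\end{lem}

\begin{proof}
Use the Cayley graph of a generating set adapted to the free product, and call the cosets of its one-ended terms \emph{blocks}. The \emph{gate} of an end $\eta$ in a block $P$ is the vertex at which rays from $P$ to $\eta$ leave $P$. If $\eta$ is the end of $P$, its gate is $\eta$ itself. Given three distinct ends, either some vertex separates them pairwise, or there is a unique block in which their gates are distinct.

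Let $\tau$ range over a finite generating set of $\Lambda$. It carries each block $P$ to within bounded distance of a block $\tau P$. If the gate $u$ of $\eta$ in $P$ is a vertex, then a ball of bounded radius about $\tau(u)$ separates $\tau\eta$ from the end of $\tau P$. Since $\tau P$ is one-ended, the gate of $\tau\eta$ in $\tau P$ is boundedly close to $\tau(u)$.

We claim that there is $C$ with the following property. For any three distinct ends $\eta_1,\eta_2,\eta_3$ fixed by $\Lambda$, some $u\in N$ is moved at most $C$ by each $\tau$, and the ball of radius $C$ about $u$ separates $\eta_1$ from $\eta_2$.

Fix a large $R$. Suppose first that a ball of radius $R$, with center $u$, separates the three ends pairwise. Then so does a ball of bounded radius about $\tau(u)$. Two balls with this property must meet, and the claim follows. If there is no such ball, the three gates in some block $P$ are pairwise more than $R$ apart. Since $R$ is large, the three gates in $\tau P$ are distinct, and so $\tau P=P$. We then take for $u$ a gate of $\eta_1$ or $\eta_2$ that is a vertex.

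No finite set separates infinitely many ends pairwise. So, if $\Lambda$ fixes infinitely many ends, there are infinitely many such $u$. Two of them, $u\neq u'$, satisfy $u^{-1}\tau(u)=u'^{-1}\tau(u')$ for all generators $\tau$. Then $\Lambda$ fixes $u'u^{-1}$, a contradiction.
\end{proof}

For free groups, the next lemma is contained in \cite{LL}.

\begin{lem}\label{lem:periodic}
Let $M\neq1$ be a subgroup of $N$ of finite Kurosh rank, and let $\tau\in\Aut(N)$ satisfy $\tau(M)=M$. Then some nontrivial power of $\tau$ fixes a point of the limit set of $M$ in $E$.
\end{lem}

\begin{proof}
We use induction on the Kurosh rank. In rank one, the limit set has one or two points. Otherwise, choose a maximal proper $\tau$-invariant free factor system of $M$ that carries the intersections of $M$ with the factors. Relative to this system $\tau$ is irreducible, so it has a train track representative \cite{FM}.

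This means the following. There is an $M$-tree $T$ with trivial edge stabilizers and finite quotient, whose vertex stabilizers have smaller Kurosh rank. There is a map $f:T\to T$ with $f(my)=\tau(m)f(y)$, all of whose iterates are injective on edges. It stretches every edge by the same factor $\lambda\geq1$, and it is an isometry if $\lambda=1$. The ends of $T$ embed in the limit set of $M$, and $f$ acts on them as $\tau$ does.

If a power of $f$ fixes a vertex with nontrivial stabilizer, we apply the induction hypothesis to that stabilizer. Assume that this does not happen. If $f$ has no fixed point, then following the direction from $y$ to $f(y)$ leads to an end fixed by $f$.

Otherwise $f$ fixes a point $p$, which has finite valence, and some direction at $p$ is periodic. If $\lambda>1$, the iterates of a short segment in this direction form a periodic ray. If $\lambda=1$, then $T$ has no vertex with nontrivial stabilizer, since $f$ would permute the finitely many such vertices nearest to $p$. So $T$ is locally finite. Given $m\neq1$, a power of $f$ fixes $mp$. The same power of $\tau$ fixes $m$ and the ends of its axis.
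\end{proof}

\begin{lem}\label{lem:smallinert}
Suppose that $N$ has infinitely many ends or is a closed surface group. Let $Y\subset S$ be a sphere with four holes or a torus with two holes, with connected complement. Then $Y$ is inert.
\end{lem}

\begin{proof}
Take the Humphries curves, consisting of a chain $h_1,\dots,h_{2g}$ and a curve $h_0$ meeting $h_4$. Their twists generate $\Gamma$. If $Y$ is a torus, we may assume that it is a regular neighborhood of $h_1\cup h_2\cup h_3$. If $Y$ is a sphere, we may assume that it is bounded by $h_1$, $h_3$, $h_5$ and a boundary curve of a regular neighborhood of $h_1\cup\dots\cup h_5$.

Each $h_i$ either misses $\partial Y$ or meets $Y$ in one arc joining distinct boundary curves. In the second case, a regular neighborhood of $Y\cup h_i$ has connected complement and is homeomorphic to $S_{2,1}$ or $S_{1,3}$. Since $g\geq4$, it is disjoint from a translate of $Y$.

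Suppose that $Y$ is active. For each translate $X$ of $Y$, let $A(X)$ be the set of elements of $N$ that are supported in $X$ and nontrivial on $X$. It is not empty, by Lemma \ref{lem:active}. If $X$ and $X'$ are disjoint, then any element of $A(X)$ and any element of $A(X')$ generate a copy of $\Z^2$. So $N$ is not a surface group.

In a free product, this shows that $A(X)$ lies in a unique factor, and that disjoint translates give the same factor. By the previous paragraph, $Y$ and $T_{h_i}Y$ give the same factor for every $i$. This factor is therefore normalized by $\Gamma$, which is absurd.
\end{proof}

\begin{thm}\label{thm:oneended}
The group $N$ is one-ended and is not virtually a closed surface group.
\end{thm}

\begin{proof}
Suppose otherwise. Passing to a characteristic subgroup of finite index, we may assume that $N$ has infinitely many ends or is the fundamental group of a closed orientable hyperbolic surface.

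Write $S$ as a cyclic union of tori with two holes $B_1,\dots,B_{g-1}$, where $\partial B_i=\{d_i,d_{i+1}\}$ and indices are taken modulo $g-1$. Choose curves $a_i,a_i'$ that cut $B_i$ into two pairs of pants and separate $d_i$ from $d_{i+1}$ in $B_i$. The curves $d_i,a_i,a_i'$ form a pants decomposition $P$. Let $Y_i$ be the sphere with four holes that contains $d_{i+1}$ and is bounded by $a_i,a_i',a_{i+1},a_{i+1}'$. By Lemma \ref{lem:smallinert}, all $B_i$ and $Y_i$ are inert.

Let $\sigma$ be any of the systems $P$, $P\setminus\{a_i,a_i'\}$ and $P\setminus\{d_{i+1}\}$. We claim that no nontrivial element of $N$ fixes all curves of $\sigma$. By inertness, such an element is a product of powers of twists about curves of $\sigma$. If it twisted about some curve, it would be nontrivial on the $B_j$ or $Y_j$ in which that curve is essential. This proves the claim. Let $\Lambda_\sigma$ be the group generated by the twists about the curves of $\sigma$.

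\smallskip
Suppose first that $N$ is a surface group. Since $\Lambda_P\cap N=1$, the group $\Lambda_P\cong\Z^{3g-3}$ embeds in $\Out(N)$, which is itself an extended mapping class group. So a subgroup $\Lambda'$ of finite index in $\Lambda_P$ fixes the conjugacy class of some $n\neq1$. The centralizer of $n$ in $N\Lambda'$ maps onto $\Lambda'$ with infinite cyclic kernel. This is impossible, since solvable subgroups of $\Gamma$ are virtually abelian of rank at most $3g-3$ \cite{BLM}.

\smallskip
Suppose now that $N$ has infinitely many ends. Let $\Per(\sigma)\subset E$ be the set of ends with finite $\Lambda_\sigma$-orbit. For each $m\geq1$, the $m$th powers of the twists about the curves of $\sigma$ fix only finitely many ends in common, by Lemma \ref{lem:finiteends}. The group $\Lambda_P$ permutes these ends. Hence $\Per(\sigma)=\Per(P)$ for each of the above systems $\sigma$.

The set $\Per(P)$ is not empty. To see this, enumerate the curves of $P$, and let $M_j$ be the group of elements of $N$ that fix the first $j$ of them. Then $M_0=N$, and $M_{j+1}$ is the fixed subgroup of the $(j+1)$st twist acting on $M_j$. The fixed subgroup of an automorphism of a finite free product that permutes the conjugacy classes of the terms has finite Kurosh rank \cite{Sy}. So each $M_j$ has finite Kurosh rank.

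Take the last $j$ with $M_j\neq1$. Lemma \ref{lem:periodic} gives an end in the limit set of $M_j$ that is fixed by a power of the $(j+1)$st twist. It is also fixed by the first $j$ twists. By Lemma \ref{lem:finiteends}, these $j+1$ automorphisms fix only finitely many ends in common, and $\Lambda_P$ permutes these ends. So this end lies in $\Per(P)$.

Let $H$ be the stabilizer of $\Per(P)$ in $\Gamma$. It contains the stabilizer of each $\sigma$. So it contains a rotation taking each $d_i$ to $d_{i+1}$, and it contains the twist about any curve in any $B_i$ or $Y_i$. The surface obtained by cutting along $d_1$ has a standard system of twist generators \cite[\S2]{LP} consisting of its boundary curves, the curves $a_1,a_1',a_2$, and a chain of curves lying in $B_1,Y_1,B_2,\dots,B_{g-1}$, respectively. Hence $H$ contains the stabilizer of the oriented curve $d_1$.

It follows that if a curve lies in the orbit $Hd_1$, then so does every curve that cobounds a torus with two holes with it. By iteration, so does every disjoint homologous curve. Any two homologous curves are joined by a sequence of successively disjoint homologous curves \cite{Pu}. So $H$ is transitive on the oriented curves homologous to $d_1$, and $H$ contains the Torelli group $\mathcal I$.

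The group $M=N\cap\mathcal I$ is normal in $\Gamma$. It is nontrivial, since it contains $[N,\mathcal I]$. The ends with finite $M$-orbit form an $N$-invariant set with at most two points, so there are none. Since $M$ preserves $\Per(P)$, this set is infinite.

Choose three ends $\eta_1,\eta_2,\eta_3\in\Per(P)$ and a pseudo-Anosov element $n\in M$. Some nontrivial power $\tau$ of $T_{d_1}$ fixes all $\eta_i$ and all $n\eta_i$. Then $n^{-1}\tau n\tau^{-1}\in N$ fixes three ends, and so is trivial. But a pseudo-Anosov element does not commute with a nontrivial power of a twist. This contradiction completes the proof.
\end{proof}

\section{Automorphisms of finitely generated normal subgroups}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\beta:N_1\to N_2$ be an isomorphism. Put
\[
M_1=\Gamma_0\cap\beta^{-1}(N_2\cap\Gamma_0),\qquad M_2=\beta(M_1).
\]
Then $M_i$ is normal of finite index in $N_i$. The finitely generated group $N_i$ has only finitely many subgroups of each finite index. So the normalizer $G_i$ of $M_i$ in $\Gamma_0$ has finite index. By Theorem \ref{thm:finite}, $G_i$ has finite index in $\Aut(M_i)$.

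The isomorphism $\Aut(M_1)\to\Aut(M_2)$ induced by $\beta$ therefore restricts to an isomorphism between subgroups of finite index in $G_1$ and $G_2$. This isomorphism extends $\beta|_{M_1}$. By (P3), it is conjugation by some $h\in\Gamma^*$.

For $n\in N_1$, the elements $\beta(n)$ and $hnh^{-1}$ induce the same automorphism of $M_2$. Since $M_2$ has trivial centralizer, they are equal. For the same reason, $h$ is unique.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $\Gamma^*$ has no nontrivial finite normal subgroup, so $N\cap\Gamma_0$ is nontrivial. By Theorem \ref{thm:oneended}, $N$ is one-ended and is not virtually a closed surface group. Every subgroup of finite index in $N$ has these properties, is finitely generated, and has a normalizer of finite index.

By Theorem \ref{thm:general}, every isomorphism between two such subgroups is conjugation by a unique element of $\Gamma^*$. Hence the maps $\Gamma^*\to\Aut(N)$ and $\Gamma^*\to\Comm(N)$ are isomorphisms. The first carries $N$ onto $\Inn(N)$, which gives the diagram. Finally, a normal subgroup isomorphic to $N$ is conjugate to $N$ by Theorem \ref{thm:general}, and so is equal to $N$.
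\end{proof}

The same proof applies to a nontrivial finitely generated subgroup $N$ that is normal in $\Gamma$ but not in $\Gamma^*$. In that case it gives $\Aut(N)\cong\Gamma$.

\begin{thebibliography}{99}

\bibitem{Be} J. Behrstock, Asymptotic geometry of the mapping class group and Teichm\"uller space, Geom. Topol. 10 (2006).

\bibitem{BDS} J. Behrstock, C. Dru\c{t}u and M. Sapir, Median structures on asymptotic cones and homomorphisms into mapping class groups, Proc. London Math. Soc. 102 (2011); addendum, arXiv:1005.5056.

\bibitem{BeM} J. Behrstock and Y. Minsky, Centroids and the rapid decay property in mapping class groups, J. London Math. Soc. 84 (2011).

\bibitem{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, Publ. Math. IH\'ES 122 (2015).

\bibitem{BLM} J. Birman, A. Lubotzky and J. McCarthy, Abelian and solvable subgroups of the mapping class group, Duke Math. J. 50 (1983).

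\bibitem{Bo} B. Bowditch, Tight geodesics in the curve complex, Invent. Math. 171 (2008).

\bibitem{BM1} T. Brendle and D. Margalit, Commensurations of the Johnson kernel, Geom. Topol. 8 (2004).

\bibitem{BM2} T. Brendle and D. Margalit, Normal subgroups of mapping class groups and the metaconjecture of Ivanov, J. Amer. Math. Soc. 32 (2019).

\bibitem{CEP} T. Church, M. Ershov and A. Putman, On finite generation of the Johnson filtrations, J. Eur. Math. Soc. 24 (2022).

\bibitem{CMM} M. Clay, J. Mangahas and D. Margalit, Right-angled Artin groups as normal subgroups of mapping class groups, Compos. Math. 157 (2021).

\bibitem{Co} D. Cooper, Automorphisms of free groups have finitely generated fixed point sets, J. Algebra 111 (1987).

\bibitem{DF} F. Dahmani and K. Fujiwara, Copies of a one-ended group in a mapping class group, arXiv:0709.0797.

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, Mem. Amer. Math. Soc. 245 (2017).

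\bibitem{EH} M. Ershov and S. He, On finiteness properties of the Johnson filtrations, Duke Math. J. 167 (2018).

\bibitem{Fa} B. Farb, Some problems on mapping class groups and moduli space, Proc. Sympos. Pure Math. 74 (2006).

\bibitem{FI} B. Farb and N. V. Ivanov, The Torelli geometry and its applications: research announcement, Math. Res. Lett. 12 (2005).

\bibitem{FM} S. Francaviglia and A. Martino, Stretching factors, metrics and train tracks for free products, Illinois J. Math. 59 (2015).

\bibitem{GH} D. Groves and M. Hull, Homomorphisms to acylindrically hyperbolic groups I: Equationally noetherian groups and families, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{Gu} V. Guirardel, Actions of finitely generated groups on $\R$-trees, Ann. Inst. Fourier 58 (2008).

\bibitem{GL} V. Guirardel and G. Levitt, JSJ decompositions of groups, Ast\'erisque 395 (2017).

\bibitem{Iv1} N. V. Ivanov, \emph{Subgroups of Teichm\"uller Modular Groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

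\bibitem{Iv2} N. V. Ivanov, Automorphisms of complexes of curves and of Teichm\"uller spaces, Internat. Math. Res. Notices (1997), no. 14.

\bibitem{Iv3} N. V. Ivanov, Fifteen problems about the mapping class groups, Proc. Sympos. Pure Math. 74 (2006).

\bibitem{Ko} M. Korkmaz, Automorphisms of complexes of curves on punctured spheres and on punctured tori, Topology Appl. 95 (1999).

\bibitem{LP} C. Labru\`ere and L. Paris, Presentations for the punctured mapping class groups in terms of Artin groups, Algebr. Geom. Topol. 1 (2001).

\bibitem{LL} G. Levitt and M. Lustig, Periodic ends, growth rates, H\"older dynamics for automorphisms of free groups, Comment. Math. Helv. 75 (2000).

\bibitem{Luo} F. Luo, Automorphisms of the complex of curves, Topology 39 (2000).

\bibitem{MM1} H. Masur and Y. Minsky, Geometry of the complex of curves I: Hyperbolicity, Invent. Math. 138 (1999).

\bibitem{MM2} H. Masur and Y. Minsky, Geometry of the complex of curves II: Hierarchical structure, Geom. Funct. Anal. 10 (2000).

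\bibitem{MP} J. D. McCarthy and A. Papadopoulos, Automorphisms of the complex of domains, arXiv preprint, 2006.

\bibitem{McL} A. McLeay, Geometric normal subgroups in mapping class groups of punctured surfaces, arXiv:1810.00742.

\bibitem{Pa} F. Paulin, Outer automorphisms of hyperbolic groups and small actions on $\R$-trees, in \emph{Arboreal Group Theory}, Springer, 1991.

\bibitem{Pu} A. Putman, A note on the connectivity of certain complexes associated to surfaces, Enseign. Math. 54 (2008).

\bibitem{RS} K. Rafi and S. Schleimer, Curve complexes are rigid, Duke Math. J. 158 (2011).

\bibitem{Sy} M. Sykiotis, Stable representatives for symmetric automorphisms of groups and the general form of the Scott conjecture, Trans. Amer. Math. Soc. 356 (2004).

\bibitem{Wr} A. Wright, Spheres in the curve graph and linear connectivity of the Gromov boundary, arXiv:2304.03004.

\end{thebibliography}

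\end{document}
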